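\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\varepsilon}
\newcommand{\UU}{\mathbf{U}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{definition}{Definition}
\newtheorem*{theorem}{Main Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{coro}{Corollary}

\title[Unbounded spreading of nonnegative vorticity]{Existence of nonnegative vorticities with unbounded spreading for the planar Euler equations}
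\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the planar Euler equations with a nonnegative, bounded and compactly supported vorticity. The diameter of the support is known to grow at most like $(t\log t)^{1/4}$, which leaves open whether it can be unbounded at all. We construct a solution for which this diameter tends to infinity and exceeds a positive power of $t$ along a sequence of times. The proof starts from the desingularization of a homoclinic orbit of four point vortices. A Newton scheme, combined with an arithmetic lemma on polynomials with coefficients in $\{0,\pm1\}$, produces four patches which keep their shape forever while pushing fluid arbitrarily far away. This fluid is then loaded with a sequence of smaller and smaller patches.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the large time behavior of the incompressible Euler equations in the plane,
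\begin{equation}\label{euler}
\left\{\begin{array}{l}
\partial_t\omega+u\cdot\nabla\omega=0,\quad (t,x)\in\RR\times\RR^2,\\
u=-\nabla^\perp\psi,\quad \psi=-\frac1{2\pi}\log|\cdot|*\omega,\\
\omega_{|t=0}=\omega_0.
\end{array}\right.
\end{equation}
By the theorem of Yudovich \cite{Y}, a bounded and compactly supported datum $\omega_0$ generates a unique global solution, which is transported by a flow of area preserving homeomorphisms. We are interested in
$$
d(t)=\operatorname{diam}\operatorname{supp}\omega(t).
$$

Since the velocity is bounded, $d(t)$ grows at most linearly. When the vorticity changes sign this rate is attained, as shown by Iftimie, Sideris and Gamblin \cite{ISG} with two counter-rotating pairs moving apart. Zbarsky \cite{Zb} obtained the rate $t^{1/2}$ with three patches of mixed signs. The situation is very different when $\omega_0\geq0$. The conservation of $\int|x|^2\omega\,dx$ then keeps the bulk of the vorticity in a bounded region, and it confines any finite system of positive point vortices for all time. Marchioro \cite{Mar} proved that $d(t)=O(t^{1/3})$, and this was improved in \cite{ISG} to $d(t)=O\big((t\log t)^{1/4}\big)$. We refer to the recent preprint \cite{FGL} for large growth of the diameter of patches. To our knowledge, no nonnegative solution with unbounded $d(t)$ was known. The question also arises in stability theory, because the energy method for non radial rotating patches works only as long as the support stays confined, see \cite{Tang}.

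The nonnegative solutions that are well understood for all time have bounded support. Among them are the rotating patches of Burbea \cite{Bur}, and the corotating pairs that Hmidi and Mateu \cite{HM} obtained by desingularizing two point vortices in the contour dynamics equations. These pairs were continued globally in \cite{GH}. Non rigid motions lead to small divisors, because the waves on the boundary of a patch can resonate with the strain it experiences. Berti, Hassainia and Masmoudi \cite{BHM} overcame this difficulty for quasi-periodic patches near ellipses. Hassainia, Hmidi and Masmoudi \cite{HHM} did so for the periodic leapfrogging of two counter-rotating pairs. For general point vortex motions, the approximation by concentrated vorticity is justified on long but finite time intervals, see \cite{MP,Mey}.

We shall push the desingularization method to a class of aperiodic motions, and use it to show that nonnegative vorticity need not stay confined.

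\begin{theorem}
There exists $\kappa>0$ with the following property. For any $\eta>0$ there are a measurable subset $D$ of the unit disc and a datum $\omega_0$ with
$$
\chi_D\le\omega_0\le(1+\eta)\chi_D,
$$
such that the solution of \eqref{euler} satisfies
\begin{enumerate}
\item $\displaystyle\lim_{t\to+\infty}d(t)=+\infty$;
\item $\displaystyle\limsup_{t\to+\infty}\,t^{-\kappa}d(t)=+\infty$.
\end{enumerate}
\end{theorem}

\begin{remark}
By the second assertion, the bound of \cite{ISG} cannot be replaced by a logarithmic one, nor by $t^{o(1)}$. Our exponent $\kappa$ is very small, and we make no claim about the optimality of $1/4$.
\end{remark}

\begin{remark}
The solution is a limit of finite sums of patches. Their vorticity levels are the parameters used to avoid resonances, which explains the factor $1+\eta$. The proof gives neither $\eta=0$ nor a smooth datum.
\end{remark}

Let us describe the proof. A fluid particle at a large distance $r$ from a cluster of vortices turns around it with angular velocity of order $r^{-2}$. Its radial velocity is of order $r^{-3}$ and is governed by the complex moment $m_2=\int x^2\omega\,dx$. Suppose that the cluster can perform, in any order, two loops $A$ and $B$. Repeating $A$ merely shears the distant fluid. Inserting one loop $B$ displaces it radially by an amount of order $r^{-3}$, with a sign that depends on the angle. If these insertions are separated by long enough waiting times, each of them pushes a piece of a material curve further out. Four identical point vortices possess such loops, built from a homoclinic orbit.

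Two difficulties appear for the Euler equations. First, each change of loop excites waves on the boundaries of the patches, and infinitely many changes are needed. We cancel these waves by interference. At each step of a Newton scheme, $A$ and $B$ are replaced by two longer words whose difference is encoded by a polynomial with coefficients in $\{0,\pm1\}$. This polynomial must be tiny at the Floquet multipliers of the waves. It must not be small at the multiplier seen by the distant fluid, since otherwise the transport would disappear too. Lemma \ref{poly} provides such a polynomial.

Second, the transported fluid has to carry vorticity, and this vorticity acts on the cluster forever. We therefore park it, as a small coherent patch called a satellite, on a distant hyperbolic trajectory, and we include it in the scheme. Its past is obtained by solving \eqref{euler} backward, which is harmless when the satellite is small enough. The theorem follows by adding infinitely many satellites.

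Several ingredients are classical. The straightening of the flow on the boundary of a patch is used in \cite{BHM,HHM}. We treat it, together with the diagonalization of the linearized operator, as part of the unknown, in the spirit of \cite{Mos,LGJV}. The elliptical satellites are those of Kida \cite{Kida}. The transport mechanism is that of the standard map in the anti-integrable regime \cite{AA}. The proof of Lemma \ref{poly} borrows from the arguments of Erd\H{o}s and Pisot on exponential sequences close to the integers, see \cite{Erd,Sal}.

The paper is organized as follows. Section \ref{prelim} contains the function spaces, the arithmetic lemma and the point vortex orbit. In Section \ref{model} we write the equations of the patches and linearize them. The loops are constructed in Section \ref{loops} and the satellites in Section \ref{satel}. In Section \ref{final} we pass to exact solutions and prove the Main Theorem.

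\medskip
{\bf Notation.} We identify $\RR^2$ with $\CC$, and we set $x^\perp=ix$ and $x\times y=\im(\bar xy)$. For functions of $\theta$, a prime denotes $\partial_\theta$. The positive constants $C$ and $c$ may vary from line to line, and they depend only on the orbit fixed in Proposition \ref{pv} unless stated otherwise. Holomorphy always refers to the complexification of the real coordinates. Thus $x$ and $\bar x$ become independent variables, and formulas containing $\re$, $\im$ or a bar are continued analytically.

\section{Preliminaries and background}\label{prelim}

We shall use the following standard stability property, see \cite{MP}. Suppose that a sequence of data is uniformly bounded, is supported in a fixed ball and converges in $L^1$. Then, uniformly on bounded time intervals, the solutions converge in $L^1$ and their flows converge uniformly.

\subsection{Analytic curves}\label{curves}
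For $1\le\sigma\le3$ and $f(\theta)=\sum f_je^{ij\theta}$ we use the algebra norm
$$
\|f\|_\sigma=\sum_j(1+|j|)e^{\sigma|j|}|f_j|.
$$
Let $e(\theta)=e^{i\theta}$, and let $Y$ be a curve with $\|Y-e\|_\sigma<c$, bounding a domain $\Delta$. Then
\begin{equation}\label{split}
\log|Y(\theta)-Y(\theta')|=\log|e^{i\theta}-e^{i\theta'}|+k_Y(\theta,\theta'),\qquad
k_Y=\re\log\frac{Y(\theta)-Y(\theta')}{e^{i\theta}-e^{i\theta'}}.
\end{equation}
The first kernel acts on $e^{ij\theta}$, $j\ne0$, as multiplication by $-\pi/|j|$. The divided difference of $e^{ij\theta}$ is a sum of $|j|$ monomials of total degree at most $|j|+1$. Hence $Y\mapsto k_Y$ is bounded and holomorphic, with values in the algebra of double Fourier series which are summable with the weight $e^{\sigma(|j|+|j'|)}$.

We denote by $U(Y)$ the velocity induced by $\chi_\Delta$, evaluated on $Y$. By Green's formula, $U(Y)$, the stream function on $Y$ and the energy of $\chi_\Delta$ are integrals of polynomials in $Y$ and $Y'$ against \eqref{split} or against $1$. They are therefore holomorphic in $Y$, with bounds $Cd^{-C}$ in the norm $\|\cdot\|_{\sigma-d}$.

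\subsection{Polynomials with small coefficients}
We use the theorem of Blanksby and Montgomery \cite{BM} in the following weak form. A nonzero algebraic integer of degree at most $d$, all of whose conjugates have modulus at most $1+cd^{-3}$, is a root of unity.

\begin{lemma}\label{poly}
Let $n$ be a large integer, $L=n^{60}$ and $|z|=1$. Consider at most $n$ nonzero complex numbers $\mu$. Assume that each of them is at distance at least $n^{-20}$ from $z$, from $\bar z$ and from the roots of unity of order at most $n^7$. Then there is a polynomial $F$ of degree less than $L$, with coefficients in $\{0,\pm1\}$, such that
$$
|F(z)|\geq1\qquad\hbox{and}\qquad |F(\mu)|\le e^{-n}\max(1,|\mu|)^L\quad\hbox{for every }\mu.
$$
\end{lemma}

\begin{proof}
Assume the contrary. For $0\le j\le L$, let $g_j$ be the vector with components $\mu^j\max(1,|\mu|)^{-L}$.

{\bf Step 1: a sequence close to the integers.} Let $b_j,b_j'$ be independent fair bits. Set $F(X)=\sum_{j<L}(b_j-b'_j)X^j$ and $Z=\sum_{j<L}(b_j-b_j')g_j$. The values of $\sum b_jg_j$ can be covered by $e^{Cn^2}$ cells of diameter $e^{-2n}$. By the Cauchy--Schwarz inequality, $|Z|\le e^{-2n}$ with probability at least $e^{-Cn^2}$. By assumption, $|Z|\le e^{-n}$ implies $|F(z)|<1$. Hence, for each $\alpha\in\{n^{-4},in^{-4}\}$,
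$$
\mathbb E\Big[\exp\big(-\pi e^{4n}|Z|^2\big)\cos\big(2\pi\re(\alpha F(z))\big)\Big]\geq e^{-Cn^2}.
$$
The exponential is the average of $e^{2\pi i\re(\xi\cdot Z)}$ over a Gaussian vector $\xi$ of scale $e^{2n}$. The left side is thus the average of
$$
\prod_{j<L}\cos^2(\pi x_j),\qquad x_j=\re(\xi\cdot g_j+\alpha z^j).
$$
The event $|\xi|>e^{3n}$ has probability less than $e^{-e^n}$. So there is $|\xi|\le e^{3n}$ with $\sum\operatorname{dist}(x_j,\ZZ)^2\le Cn^2$. Consequently there is an interval of length $n^{40}$, common to both values of $\alpha$, on which $|x_j-k_j|\le n^{-8}$ for some integers $k_j$ with $|k_j|\le e^{4n}$.

{\bf Step 2: the integers form a quasi-polynomial.} By the pigeonhole principle there is a nonzero polynomial $F_0$ of degree at most $n^3$, with coefficients in $\{0,\pm1\}$, such that $|F_0(\mu)|\le e^{-4n}\max(1,|\mu|)^{n^3}$ for every $\mu$. Let $\mathsf S$ be the shift of sequences. Inside our interval the integers $(F_0(\mathsf S)k)_j$ have modulus less than $1$, so they vanish. After removing $n^3$ indices at each end, $k$ is the restriction of an integer linear recurrence sequence. Its minimal polynomial is monic with integer coefficients, has nonzero roots and has degree $d\le n^3$.

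Suppose $d\geq1$, and let $\mathsf C$ be the companion matrix. The Hankel matrices $H_j=(k_{j+a+b})_{0\le a,b<d}$ have nonzero integer determinants and satisfy $H_{j+l}=H_j\mathsf C^l$. Cramer's rule gives $\|\mathsf C^l\|\le e^{Cn^4}$ for $l=\lfloor n^{40}/2\rfloor$. All the roots therefore have modulus at most $1+Cn^{-36}$. By \cite{BM} they are roots of unity, and their orders are at most $2d^2\le n^7$. In all cases,
$$
k_j=\sum_\varsigma p_\varsigma(j)\,\varsigma^j,
$$
with at most $n^3$ such roots $\varsigma$ and with polynomials $p_\varsigma$ of degree less than $n^3$.

{\bf Step 3: the integers vanish.} For $|\varsigma|=1$ consider the averaging operator
$$
\mathcal A_\varsigma=\Big(n^{-21}\sum_{0\le l<n^{21}}\varsigma^{-l}\mathsf S^l\Big)^n.
$$
It has norm at most $1$ on $\ell^\infty$ and involves at most $n^{22}$ consecutive terms. If $\varsigma$ is one of our roots, or if $\varsigma=z$, it reduces the components of $g$ and $\bar g$ to size $(2/n)^n$. Hence $|\mathcal A_\varsigma k|\le2n^{-4}$.

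Let $\mathsf p$ be the largest supremum of the $|p_\varsigma|$ on the real interval. Markov's inequality bounds their derivatives by $Cn^{-34}\mathsf p$, and distinct roots are at least $n^{-14}$ apart. Therefore
$$
(\mathcal A_\varsigma k)_j=p_\varsigma(j)\varsigma^j+O(n^{-9}\mathsf p).
$$
It follows that $\mathsf p\le3n^{-4}$, so that $|k_j|<1$ and $k=0$.

We now have $|x_j|\le n^{-8}$. Applying $\mathcal A_z$ gives $\alpha z^j+\bar\alpha\,a\,\bar z^j=O(n^{-8})$, where the number $a$ does not depend on $\alpha$. This cannot hold for both values of $\alpha$.
\end{proof}

\subsection{Four point vortices}
Consider four point vortices of circulation $2\pi$,
$$
\frac{d\bar q_k}{dt}=-i\sum_{l\neq k}\frac1{q_k-q_l}.
$$
We write $m_l=\int x^l\omega$ for the complex moments, $E$ for the energy and $I=\int|x|^2\omega$. The first integrals are collected in $\mathcal C=(E,I,m_1)\in\RR^4$.

By a {\it chart} we mean an analytic local diffeomorphism $q=e^{i\vartheta}\mathbf x(s,\xi,\mathbf c)$ with the following properties. The map $\mathbf x$ is $1$-periodic in $s$, the variable $\xi$ ranges in a planar open set, and $\mathbf c$ is close to a value $\mathbf c_0$ for which $m_1=0$. Moreover $\mathcal C(\mathbf x)=\mathbf c$, and $ds/dt>0$ along the motion. On the level $\mathbf c_0$ the dynamics becomes
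$$
\frac{d\xi}{ds}=f(s,\xi),\qquad\frac{d\vartheta}{ds}=\Omega(s,\xi),\qquad\frac{dt}{ds}=\tau(s,\xi)>0.
$$
For a path $W$ defined for $0\le s\le T$ we set
\begin{equation}\label{Q}
\Theta_W=\int_0^T\Omega\,ds,\qquad z_W=e^{2i\Theta_W},\qquad Q_W=\int_0^T\tau\,m_2\exp\Big(2i\int_0^s\Omega\Big)ds,
\end{equation}
where $m_2$ is computed in the rotating frame. Thus $Q_W$ is the time integral of $m_2$ in the fixed frame, and $Q_{WW'}=Q_W+z_WQ_{W'}$ for a concatenation.

Along a periodic solution $W$ with $z_W\ne1$, the moment $m_2$ of the fixed frame has a unique primitive in $t$ of the form $e^{2i\vartheta}G(s)$ with $G$ periodic. For an orbit joining two hyperbolic periodic solutions of this kind, we define the {\it kick} as the limit of $\int m_2\,dt-[e^{2i\vartheta}G]$ when the two ends go to infinity. At each end, $G$ is that of the corresponding periodic solution.

Splitting of separatrices for four vortices goes back to Ziglin \cite{Zig}, see also \cite{CMNO}. We also need the kick, so we give a proof.

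\begin{proposition}\label{pv}
There is a chart in which the equation for $\xi$ has a hyperbolic $1$-periodic solution with $\Theta/\pi$ irrational, and a transverse homoclinic orbit to it with nonzero kick.
\end{proposition}

\begin{proof}
Write $q_k=o+ae^{2\pi ik/3}+be^{-2\pi ik/3}$ for $k\le3$ and $q_4=o+Z$. Set $\mathsf D=a^3-b^3$ and $\mathcal I=|a|^2+|b|^2$. For large $Z$,
\begin{gather*}
\dot{\bar a}=-i\frac{a^2}{\mathsf D}+i\frac b{Z^2}+O(Z^{-3}),\qquad
\dot{\bar b}=i\frac{b^2}{\mathsf D}+i\frac a{Z^2}+O(Z^{-3}),\\
\dot{\bar Z}=-4i\Big(\frac1Z+\frac{2ab}{Z^3}\Big)+O(Z^{-4}).
\end{gather*}
We fix the first integrals by the conditions
$$
m_1=0,\qquad 3\mathcal I+\tfrac34|Z|^2=3+\tfrac34R^2,\qquad|\mathsf D|\prod_{k\le3}|q_4-q_k|=2^{-1/2}R^3.
$$
As coordinates we take $\xi=b/a$, with $\re\xi>0$, together with $\vartheta=\frac12\arg(ab)$ and $2\pi s=\vartheta-\arg Z$. For large $R$ the integrals determine $|ab|$ and $|Z|$ in a nondegenerate way, and the reduced equations are analytic in $1/R$ up to $1/R=0$.

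For $R=\infty$ we obtain the integrable motion of three vortices \cite{Aref}, with $|\mathsf D|^2=\frac12$. The first integral $\mathcal I$ is proportional to $(1+|\xi|^2)|1-\xi^3|^{-2/3}$, and it has nondegenerate saddles at $\xi=e^{\pm i\pi/3}$, where $\mathcal I=1$. On this level, $w=|a|^2-|b|^2$ satisfies $\dot w=-8\im(a^3\bar b^3)$ and $8\re(a^3\bar b^3)=3w^2-1$. It follows that
$$
\dot w^2=w^2(3-6w^2-w^4),\qquad\frac d{dt}\log(ab)=\frac{i(2-3w^2-w^4)-w\dot w}{1-w^2}.
$$
With $\mathsf e=e^{2\sqrt3\,t}$, the separatrices are given up to a rotation by
$$
w^2=\frac{\sqrt3\,\mathsf e}{\mathsf e^2+\sqrt3\,\mathsf e+1},\qquad ab=e^{2it}g(t),\qquad g=\frac12\,\frac{\mathsf e+i}{\mathsf e+e^{i\pi/6}}.
$$
Two of them join our saddles, in opposite directions, inside the sector $|\arg\xi|\le\pi/3$. They are exchanged by the relabeling $a\leftrightarrow b$. Since $w^2<\frac12$, we have $\dot\vartheta>0$ along them, so our coordinates form a chart nearby. The function $g$ has period $i\pi/\sqrt3$ and one simple pole in each period strip. By the residue theorem,
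$$
K_0\equiv\lim\Big(\int ab\,dt-\Big[\frac{ab}{2i}\Big]\Big)=\frac i2\int_\RR e^{2it}\dot g(t)\,dt\neq0.
$$

For large $R$ the saddles become hyperbolic periodic solutions, which are exchanged by the relabeling. In particular $\mathcal I$ has the same mean on both. We have $\dot{\mathcal I}=4\re(iab/Z^2)+O(R^{-3})$. By Melnikov's method \cite{GuH}, the splitting of the invariant manifolds, measured with $\mathcal I$, is
$$
4R^{-2}\re\big(iK_0e^{-2i\arg Z}\big)+O(R^{-3})
$$
in the $C^1$ sense. The leading term has simple zeros, so there are transverse heteroclinic orbits in both directions. On the periodic solutions, $\Theta-2\pi$ is positive and of order $R^{-2}$. We can thus choose $R$ arbitrarily large with $\Theta/\pi$ irrational.

Let us compute the kicks. We have $m_2/2\pi=6ab+\frac34Z^2$, and the equation for $Z$ gives
$$
\frac{m_2}{2\pi}-\frac{3}{32i}\frac d{dt}\big(Z^3\bar Z\big)=\frac{27}4ab-\frac94\overline{ab}\,e^{4i\arg Z}+O(R^{-1}).
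$$
Subtracting the derivative of $e^{2i\vartheta}$ times a function of $(s,\xi)$ does not change a kick. On the periodic solutions, the primitive of the right side is the sum of three terms: the oscillating primitive of the two leading terms, an error $O(R^{-1})$, and a term $G_0e^{2i\arg Z}$ with a constant $G_0=O(R)$. This constant is the same for both solutions by symmetry. The derivative of the last term is $O(R^{-1})$, so we may subtract it as well. As $R\to\infty$, the kick of each heteroclinic orbit is therefore
$$
2\pi\Big(\frac{27}4K_0-\frac94\overline{K_0}\,e^{4i\arg Z}\Big)+o(1)\ne0.
$$
Fix a large $R$. By the inclination lemma, there are transverse homoclinic orbits which follow the two heteroclinic orbits and spend $n$ periods in between, for every large $n$. Their kicks have the form $K_1+e^{2in\Theta}K_2+o(1)$ with $K_1K_2\ne0$. Some of them are nonzero.
\end{proof}

\section{The vortex patch model}\label{model}

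\subsection{Equations of motion}
Let $\lambda$ be large and $N\geq4$. In the rotating frame we look for
$$
\omega=\sum_{k=1}^N\zeta_k\chi_{D_k},\qquad D_k=x_k+\EE_k\Delta_k.
$$
Each $\Delta_k$ is {\it normalized}, meaning that it has area $\pi$ and centroid $0$. Its boundary is parametrized by $Y_k$. The parameters are the levels $\zeta_k$, with $|\zeta_k-\lambda|\le1$, and the circulations are $\Gamma_k=\pi\EE_k^2\zeta_k$.

For $k\le4$ we define $\EE_k$ by $\Gamma_k=2\pi$. The patches with $k\geq5$ are the {\it satellites}. They lie near circles of radii $r_k$, with $r_5\geq\lambda$ and $r_{k+1}\geq100r_k$. Their sizes are constants with $0\le\EE_k\le2^{-k}\lambda^{-2}r_k^{-1}$. When $\EE_k=0$ the satellite is called {\it massless}, and the formulas below are extended by continuity. The unknown is
$$
\UU=(\xi,x_5,\dots,x_N,Y_1,\dots,Y_N).
$$
It ranges in the complex domain where $(s,\xi)$ is close to the homoclinic orbit, $\|Y_k-e\|_\sigma<c$, and $x_k=re^{i\phi}$ with $|r-r_k|<r_k/10$ and $|\im\phi|<1$.

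Up to an additive constant, the energy is
$$
E=-\frac1{4\pi}\sum_{k\neq l}\Gamma_k\Gamma_l\big\langle\log|x_k-x_l+\EE_ky-\EE_ly'|\big\rangle-\frac1{4\pi}\sum_k\Gamma_k^2\Big\langle\log|y-y'|+\frac14\Big\rangle,
$$
where the brackets denote means over the corresponding domains $\Delta$. The last sum vanishes for discs. Put $(x_1,\dots,x_4)=\mathbf x(s,\xi,\mathbf c)$. Then the vector $\mathcal C=(E,I,m_1)$ of the whole system is a small perturbation of $\mathbf c$, and we determine $\mathbf c=\mathbf c(s,\UU)$ by requiring $\mathcal C=\mathbf c_0$. In particular $m_1=0$.

Let $w_k$ be the velocity induced by the patches other than $D_k$, and let $\langle w_k\rangle$ be its mean over $D_k$. By the definition of a chart, the linear system
$$
\partial_s\mathbf x+(\partial_\xi\mathbf x)f+(\partial_{\mathbf c}\mathbf x)\mathbf n+\Omega\,\mathbf x^\perp=\tau\big(\langle w_k\rangle\big)_{k\le4}
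$$
determines $f,\mathbf n,\Omega,\tau$ as functions of $(s,\UU)$, with $c\le\tau\le C$ for real data. Our equations are
\begin{equation}\label{sys}
\left\{\begin{array}{l}
\partial_s\xi=f,\qquad\partial_sx_k=\tau\langle w_k\rangle-\Omega x_k^\perp\quad(k\geq5),\\[4pt]
(\partial_s+\nu_k\partial_\theta)Y_k=V_k\equiv\tau\zeta_kU(Y_k)+\dfrac{\tau}{\EE_k}\big(w_k(x_k+\EE_kY_k)-\langle w_k\rangle\big)-\Omega Y_k^\perp.
\end{array}\right.
\end{equation}
The functions $\nu_k(s)$ only affect the parametrizations.

\begin{lemma}\label{true}
A real solution of \eqref{sys} becomes a solution of \eqref{euler} after the rotation of angle $\int\Omega\,ds$ and the change of time $dt=\tau\,ds$.
\end{lemma}

\begin{proof}
The boundaries move with the field $\tau u-\Omega x^\perp$, except that the first four patches undergo the additional translations $(\partial_{\mathbf c}\mathbf x)(d\mathbf c/ds-\mathbf n)$. The vector $\mathcal C$ is constant by construction. It is also preserved by the field $\tau u-\Omega x^\perp$, because $m_1=0$. Hence $(\partial_{\mathbf c}\mathcal C)(d\mathbf c/ds-\mathbf n)=0$. Since $\partial_{\mathbf c}\mathcal C$ is invertible, the translations vanish.
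\end{proof}

\subsection{The linearized operator}
Consider a normalized path $(\UU,\nu)$. Its {\it residual} $\cE$ is the left side of \eqref{sys} minus the right side, and $\cE_k$ is the component corresponding to $Y_k$. We call a function $p(\theta)$ {\it balanced} for $Y_k$ if $\int p\,d\theta=0$ and $\int pY_k\,d\theta=0$. Such a function is determined by its projection $\Pi p$ on the modes $|j|\geq2$, and their norms are comparable.

The function $\cE_k\times Y_k'$ is balanced. Indeed, the path is normalized, and $V_k$ is the trace of a divergence free field with zero mean on $\Delta_k$. Thus $\cE$ is controlled by its tangential parts and by the vector $\mathbf e$ formed by the residuals of the positions and the functions $\Pi(\cE_k\times Y'_k)$.

The components of $\mathbf e$ are indexed by a finite set $\mathcal J_0$, corresponding to $\xi,x_5,\dots,x_N$, and by the indices $(k,j)$ with $|j|\geq2$. We give the weight $1$ to the former and the weight $(1+|j|)e^{\sigma|j|}$ to the latter. For a matrix, $\|\cdot\|_\sigma$ is the sum of the moduli of the entries, each multiplied by the weights of both its row and its column. This is again an algebra norm.

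We shall use two kinds of corrections.
\begin{itemize}
\item A {\it normal correction} is given by a vector $\mathbf h=(\hat\xi,\hat x,\Pi p)$ with balanced functions $p_k$. We add $\hat\xi,\hat x$ to the positions, and we add to $Y_k$ the normal field $\hat Y_k$ with $\hat Y_k\times Y_k'=p_k$.
\item A {\it tangential correction} adds $a_kY_k'$ to $Y_k$ and $\hat\nu_k$ to $\nu_k$.
\end{itemize}
In both cases we then normalize by a dilation and a translation, which is a change of second order.

\begin{lemma}\label{lin}
The following holds up to terms which are at least quadratic in the residual, the correction and their first derivatives.
\begin{enumerate}
\item A normal correction adds $\mathcal L\mathbf h$ to $\mathbf e$, where $\mathcal L=\partial_s+\cD+\cR$. The matrix $\cD$ is diagonal, vanishes on $\mathcal J_0$, and has the entries
$$
\cD_{k,j}=i\Big(j\nu_k-\frac{\tau\zeta_k}2\sgn j\Big).
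$$
\item A tangential correction adds $\big((\partial_s+\nu_k\partial_\theta)a_k+\hat\nu_k\big)Y'_k$ to $\cE_k$ and changes nothing else.
\end{enumerate}
The right side of \eqref{sys} and the matrix $\cR$ are holomorphic in $\UU$, $\zeta$ and the sizes of the satellites. If $\lambda,r_N\le P$, they are bounded by $(P/d)^C$ in the norm $\|\cdot\|_{\sigma-d}$.
\end{lemma}

\begin{proof}
We drop the index $k$. We have $V=-\nabla^\perp\Psi(Y)$ for a stream function $\Psi(y)$, so that $V\times Y'=\partial_\theta\big(\Psi(Y)\big)$. Denote first variations by a hat, with $\hat\Psi$ taken at fixed $y$. Then
$$
\hat V\times Y'+V\times\hat Y'=\partial_\theta\big(V\times\hat Y+\hat\Psi(Y)\big).
$$
Since $(\partial_s+\nu\partial_\theta)Y'=V'+\cE'$, this yields
$$
\hat\cE\times Y'=(\partial_s+\nu\partial_\theta)p-\partial_\theta\big(\hat\Psi(Y)\big)-\hat Y\times\cE'.
$$
The function $\hat\Psi(Y)$ contains the term
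$$
-\frac{\tau\zeta}{2\pi}\int\log|Y(\theta)-Y(\theta')|\,p(\theta')\,d\theta'.
$$
By \eqref{split}, it produces the second term of $\cD$ and an operator with analytic kernel. All the other terms come from the variations of $\tau$, $\Omega$ and the fields $w_k$. They are analytic in $\theta$, and they depend on the $p_l$ through integrals against analytic functions, by Subsection \ref{curves}. The same is true for the equations of the positions. This proves (1) and the bounds.

A reparametrization does not change the domains. For $\hat Y=aY'$ we thus have $\hat V=aV'$, which gives (2).
\end{proof}

Suppose that the last satellite is massless. Order the unknowns in three blocks: all the other patches, then its position, then its shape. No block acts on an earlier one, so $\cR$ is block lower triangular. We shall simply say {\it triangular}.

\subsection{Ellipses}
For a massless satellite at the point $x$, the middle term of $V$ is $S\bar Y$, where $S=\tau\partial_{\bar x}u(x)$. Take
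$$
Y=\alpha e^{i\theta}+\beta e^{-i\theta},\qquad\alpha=\sqrt{1+|\beta|^2}.
$$
The velocity induced inside this ellipse is $\frac i2(y-\frac\beta\alpha\bar y)$, so $U(Y)=\frac i{2\alpha}e^{i\theta}$. The equation for $Y$ reduces to Kida's system \cite{Kida},
\begin{equation}\label{kida}
\partial_s\beta=i(\nu-\Omega)\beta+S\alpha,\qquad\nu=\frac{\tau\zeta}{2\alpha^2}-\Omega+\frac{\im(S\bar\beta)}\alpha.
\end{equation}
Moreover,
\begin{equation}\label{kell}
k_Y=\re\log\big(\alpha-\beta e^{-i(\theta+\theta')}\big).
\end{equation}
This kernel only couples the mode $j$ to the mode $-j$, with a coefficient $O(|\beta|^{|j|})$.

\section{Existence of accurate loops}\label{loops}

\subsection{Pairs of loops}
We choose, in this order, small constants $c_0$ and $c_1\ll c_0$, the integer $M=\lceil3/c_1\rceil$, a small constant $c_2$, and finally a large $\lambda$. The exponents in the bounds $P^C$ below do not depend on these choices. Given a small $\delta$, we set $J=\lceil\log(1/\delta)\rceil^3$ and we assume $N^3\le J$.

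\begin{definition}
A {\rm pair} consists of two paths $A$ and $B$, called {\rm letters}, and of a diagonal matrix $\Lambda$ independent of $s$. Each letter is a triple $(\UU,\nu,\Phi)$ on $[0,T]$, with $T$ an integer. Here $\UU$ is normalized, $\Phi$ is an invertible matrix, $\nu$ is piecewise continuous, and $(\UU,\Phi)$ is continuous and piecewise $C^1$. We require that $(\UU,\Phi)$ take one common value at the four endpoints.

These data are holomorphic in $\zeta$ on a polydisc with real center and radius $\varrho\le1/(TJ^2)$, and $\UU,\nu$ are real for real $\zeta$. With the notation \eqref{Q}, the {\rm kick} of the pair is
$$
\cK=Q_B-Q_A\frac{z_B-1}{z_A-1}.
$$
Finally, we require the following properties, for some number $P$ called the {\rm bound} of the pair.
\begin{itemize}
\item[(P1)] The numbers $\lambda$, $r_N$, $|\nu_k|$, $1/\varrho$, $1/|\cK|$, $\|\Lambda\|_\sigma$ and $\|\Phi^{\pm1}-1\|_\sigma$ are less than $P$.
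\item[(P2)] The gradients in $\zeta$ of $\lambda\tau$, $\Omega$, $\nu_k+\Omega-\tau\zeta_k/2$ and of the entries of $\Lambda$ have $\ell^1$ norm less than $c_2$.
\item[(P3)] The numbers $0$ and $T\re\Lambda_a$, $a\in\mathcal J_0$, are at mutual distances greater than $1$.
\item[(P4)] The angles $\Theta_A$ and $\Theta_B$ are within $c_2$ of $1$ modulo $2\pi$.
\end{itemize}
The pair has {\rm accuracy} $\delta$ if $P\le\delta^{-c_0}$ and $\|\cE\|_\sigma+\|\cF\|_\sigma<\delta$ uniformly on both letters, where
$$
\cF=\partial_s\Phi+[\cD,\Phi]+\cR\Phi-\Phi\Lambda.
$$
\end{definition}

The meaning of $\cF$ is given by the identity
\begin{equation}\label{conj}
\mathcal L\Phi=\Phi(\partial_s+\cD+\Lambda)+\cF.
\end{equation}
Any word in $A,B$ defines a path with the same residuals. A {\it substitution} replaces $A,B$ by two words of equal length, and the polydisc by a smaller one.

We shall work with the accuracies
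$$
\delta_n=\delta_0^{(3/2)^n},\qquad\delta_0=\lambda^{-2/c_0},
$$
and perform a bounded number of operations for each $n$. Each operation lowers $\sigma$, and moves the unknown $\UU$ and the quantities in (P2) and (P4), by $O(1/\log(1/\delta_n))$. The sum of these changes tends to $0$ as $\lambda\to\infty$. We start with $\sigma=3$ and with a fixed margin in these conditions and in the domain of $\UU$, and each new satellite also enters with such a margin. Hence we always keep $\sigma>2$ and a fixed margin, and we shall not mention these losses again. Gradients of small corrections are estimated by Cauchy's inequality after halving $\varrho$.

\subsection{Solving scalar equations by substitution}
Let $\gamma$ be a function given on both letters and holomorphic in $\zeta$. We say that $\gamma$ is {\it admissible} if the following three conditions hold.
\begin{itemize}
\item We have $|\gamma|\le1/\delta$ and $|\nabla_\zeta\gamma|\le CJ$.
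\item For real $\zeta$, $\re\gamma$ depends neither on $s$ nor on the letter.
\item For real $\zeta$, either $T|\re\gamma|\geq1$, or $\pm\im\partial_{\zeta_k}\gamma\geq c$ for some fixed $k$ and some fixed sign.
\end{itemize}

Put $\gamma_a=\cD_a+\Lambda_a$. For modes of order at most $J$, the coefficients
\begin{equation}\label{adm}
\gamma_a,\qquad\gamma_a-\gamma_b\quad(a\neq b),\qquad ij\nu_k\quad(j\neq0)
\end{equation}
are admissible. When only $\mathcal J_0$ is involved, this is (P3). Otherwise we use (P2), which gives
$$
\partial_{\zeta_l}\gamma_{k,j}=\frac{i\tau}2(j-\sgn j)\delta_{kl}+O(c_2|j|).
$$
For two different patches, we differentiate with respect to the level of the one carrying the higher mode. For two modes $j,j'$ of the same patch, the error is only $O(c_2|j-j'|)$, while the main term has modulus at least $\tau|j-j'|/4$.

\begin{proposition}\label{subst}
Consider a pair with $P\le1/\delta$, and at most $J^3$ equations $\partial_sy+\gamma y=g$ with admissible coefficients and with right sides holomorphic in $\zeta$. There is a substitution with the following properties.
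\begin{enumerate}
\item It yields a pair, and it multiplies $P$ and $1/\varrho$ by at most $J^C$. The two new words contain $A$ the same number of times.
\item For each equation there is a function $y$ on the new letters, holomorphic in $\zeta$ and with one common value at the endpoints, such that
$$
|y|\le J^C\varrho^{-1}\sup|g|,\qquad|\partial_sy+\gamma y-g|\le\delta^5\sup|g|.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
{\bf Step 1: choice of the parameter.} We first replace $A,B$ by $A^{l+1},BA^l$, which does not change $\cK$. By Dirichlet's principle we can choose $l$ so that $l\Theta_A$ is within $1/J$ of $2\pi\ZZ$ at the center, and so that the new length satisfies $J^{-2}\le T\varrho\le J$. We then shrink the radius to $1/(TJ^2)$.

Let $n=J^4$ and $L=n^{60}$. Set $z=z_Az_B$, and attach to each equation the number $\mu=\exp\int_{AB}\gamma$. We move the center, inside the real half polydisc, so that every $\mu$ is at distance at least $2n^{-20}$ from $z$, from $\bar z$ and from the roots of unity of order at most $n^7$. This is automatic if $T|\re\gamma|\geq1$. Otherwise $\arg\mu$ moves at speed at least $cT$ along a coordinate line, while $\arg z$ moves at speed at most $4c_2T$. The proportion of excluded parameters is thus at most $CJ^3\cdot n^{14}\cdot n^{-20}J^2<1$.

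{\bf Step 2: choice of the words.} Apply Lemma \ref{poly} to the points $\mu(1+w)$ with $w^J=L^{-3J}$, and let $F$ be the resulting polynomial. The function $F(\mu(1+w))\max(1,|\mu|)^{-L}$ is bounded by $CL$ for $|w|\le1/L$. Interpolating at these $J$ points gives
\begin{equation}\label{small}
|F(\mu(1+w))|\le e^{-J}\max(1,|\mu|)^L\qquad\hbox{for }|w|\le L^{-3}.
\end{equation}
Write $F=\sum(b_j-b'_j)X^j$ with $b_j,b_j'\in\{0,1\}$. Let $W_b$ be the word made of $L$ blocks, where the block number $j$ is $BA$ if $b_j=1$ and $AB$ otherwise. The new letters are
$$
A'=W_b(AB)^{m-L}A,\qquad B'=W_{b'}(AB)^{m-L}A.
$$
We choose $m\in[L^4,L^5]$ so that, at the center, $m\Theta_{AB}$ is within $1/J$ of $2\pi\ZZ$ and
\begin{equation}\label{nonres}
\Big|\exp\Big(\int_{A'}\gamma\Big)-1\Big|\geq n^{-21}\qquad\hbox{for every equation.}
\end{equation}
By the pigeonhole principle, the first condition holds for a proportion at least $c/J$ of the values of $m$. By Step 1, two values of $m$ violating \eqref{nonres} for the same equation differ by more than $n^7$. So a suitable $m$ exists.

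Let $T'$ be the new length, and take $1/(T'L)$ as the new radius. On this polydisc $\log\mu$ and $\log z$ vary by less than $L^{-4}$. Thus \eqref{small} applies, \eqref{nonres} persists up to a factor $2$, and $|F(z)|\geq\frac12$. We have $\Theta_{A'}=\Theta_{B'}$ and $Q_{AB}-Q_{BA}=(z_A-1)\cK$. Hence the new kick is $F(z)(z_A-1)\cK$. By (P4), this proves (1).

{\bf Step 3: resolution.} Suppose that $\re\gamma\geq0$ at the center. In the opposite case we argue in the same way, backward in time. The forward propagators are then bounded by $C$ on the new letters and the new polydisc. By \eqref{nonres}, the equation has a periodic solution on $A'$, bounded by $Cn^{21}T'\sup|g|$. We solve it on $B'$ with the same initial value.

The blocks $AB$ and $BA$ act on $y$ by affine maps with the same linear part $1/\mu$, and their constant terms differ by $O(T\sup|g|)$. The two final values therefore differ by $O\big(T|\mu^{-L}F(\mu)|\sup|g|\big)$. We remove this mismatch on $B'$ by subtracting a linear function of $s$, and \eqref{small} gives (2).
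\end{proof}

When this proposition is applied to vectors or matrices, we keep only the modes of order at most $J$. After lowering $\sigma$ by $1/\log(1/\delta)$, the remaining modes are smaller than $\delta^5$ times the original norm.

\subsection{The Newton step}
We first describe a {\it reduction step}. Let $G=\Phi^{-1}\cF$, and let $G_0$ be either $G$ or the sum of some of its blocks. By Proposition \ref{subst} and \eqref{adm}, after a substitution we can solve
$$
\partial_sW+[\cD+\Lambda,W]=\hat\Lambda-G_0+O(\delta^4\|G_0\|),\qquad\|W\|\le J^C\varrho^{-1}\|G_0\|.
$$
Here $\hat\Lambda$ is the mean of the diagonal of $G_0$. It is the same for both new letters by assertion (1), so the diagonal equations are solved by integration. The matrix $W$ lives in the same blocks as $G_0$. Replacing $(\Phi,\Lambda)$ by $(\Phi(1+W),\Lambda+\hat\Lambda)$ turns $G$ into
\begin{equation}\label{red}
(1+W)^{-1}\big(G-G_0+GW-W\hat\Lambda+O(\delta^4\|G_0\|)\big).
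\end{equation}

A {\it successor} of a pair of accuracy $\delta$ is a pair of accuracy $\delta^{3/2}$ whose data differ by at most $\delta^{1/2}$ from a substitution of the given pair.

\begin{proposition}\label{newton}
A pair of accuracy $\delta$ and bound $P$ has a successor with bound $PJ^C$, which is within $P^C\delta$ of a substitution. If the last satellite is massless and $\Phi$ is triangular, the new $\Phi$ is triangular too.
\end{proposition}

\begin{proof}
We apply Proposition \ref{subst} three times.

First we solve $(\partial_s+\cD+\Lambda)\mathbf y=-\Phi^{-1}\mathbf e$ approximately, and we make the normal correction $\mathbf h=\re(\Phi\mathbf y)$. Here the real part is that of the corresponding functions of $\theta$. The correction and its derivative in $s$ are $O(P^C\delta)$. Since $\mathcal L$ is real, \eqref{conj} and Lemma \ref{lin} show that the new vector $\mathbf e$ is $O(P^C\delta^2)$. The tangential residuals are $b_kY'_k$ with $b_k=O(P^C\delta)$.

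Next we solve $(\partial_s+\nu_k\partial_\theta)a_k+\hat\nu_k=-b_k$, the mean in $\theta$ being absorbed by $\hat\nu_k(s)$. After this tangential correction, $\cE=O(P^C\delta^2)$ and $\cF=O(P^C\delta)$.

Finally, a reduction step with $G_0=G$ gives $\cF=O(P^C\delta^2)$, and it preserves triangularity. All the corrections have common values at the endpoints. They change the kick and the quantities in (P2)--(P4) by $O(P^C\delta)$. The result follows if $c_0$ is small.
\end{proof}

If this proposition is applied at all levels from some level on, the bounds satisfy
\begin{equation}\label{subpoly}
P_n=\delta_n^{-o(1)}\qquad\hbox{as }n\to\infty.
\end{equation}

\subsection{The first pair}
We shall use twice the following {\it window construction}. Consider a solution of a planar differential equation which converges exponentially, as $s\to\pm\infty$, to a hyperbolic periodic solution of period $T_0$. Assume that the stable and unstable directions are transverse along it. Restrict it to the window $[-nT_0,(n+1)T_0]$ and to the translate of this window by $-T_0$. Let $T$ be their common length, and measure $s$ from the beginning of each window.

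The four endpoint values agree up to $O(e^{-cn})$. Normalize the stable and unstable solutions of the variational equation at the beginning of each window. With a relative error $O(e^{-cn})$, they return to their initial values multiplied by two numbers $e^{-T\Lambda_\pm}$, which are the same for both windows. The numbers $-\Lambda_\pm$ can be taken within $O(1/T)$ of the Floquet exponents. Multiplying these two solutions by $e^{s\Lambda_\pm}$, we get the columns of a matrix $\Phi$ which diagonalizes the variational equation. This matrix and its inverse are bounded independently of $n$. The remaining mismatches are removed by adding affine functions of $s$, at the cost of residuals $O(e^{-cn})$.

\begin{proposition}\label{first}
For large $\lambda$ there is a pair with four patches and accuracy $\delta_0$.
\end{proposition}

\begin{proof}
Let $\EE=\lambda^{-1/2}$, and let the ratios $\zeta_k/\lambda$ range in a fixed complex disc around $1$. We look for $Y_k$ and $\nu_k=\tau\zeta_k(\frac12+n_k)$ as functions of $(s,\xi)$. The equation for $Y_k$ takes the form
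$$
\big(\tfrac12+n_k\big)Y_k'-U(Y_k)=\EE^2\,\mathcal G_k,
$$
where $\mathcal G_k$ is holomorphic in $\EE$, $\xi$, $Y$, $\partial_sY$ and $\partial_\xi Y$. Let $Y_k$ be the normalization of $e+pe+ae^\perp$, where $p=\Pi p$ and $a$ has zero mean. By the computation of Lemma \ref{lin}, the derivative of the left side at the circle is triangular in $p$ and $(a,n_k)$. Its normal part is the multiplier $\frac i2(j-\sgn j)$ acting on $p$. Its tangential part is $n_k+\frac12a'$ plus a term in $p$.

We can therefore solve, order by order in $\EE$, for the tangential component and for the normal modes $|j|\geq2$. The three remaining normal modes then vanish to the same order, since the residual is balanced. The coefficients have finite norm for every $\sigma$, because each step loses only finitely many derivatives. There is no term of order $\EE$. At order $\EE^2$ the field $\mathcal G_k$ is linear, and \eqref{kida} gives
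\begin{equation}\label{Yexp}
Y_k=e+\EE^2\beta_k(s,\xi)e^{-i\theta}+O(\EE^3),\qquad\nu_k=\frac{\tau\zeta_k}2+O(1).
\end{equation}
We truncate the series so that the residual is less than $\delta_0^2$.

The resulting equation for $\xi$ is an $O(\EE)$ perturbation of that of Proposition \ref{pv}. The periodic solution and the homoclinic orbit persist, holomorphically in the ratios $\zeta_k/\lambda$. We apply the window construction with $n$ comparable to a large multiple of $\log(1/\delta_0)$. Since the angle $\Theta$ of the unperturbed periodic solution is an irrational multiple of $\pi$, we can choose $n$ so that (P4) holds with the constant $c_2/2$. We take the polydisc of radius $1/(TJ^2)$ centered at $(\lambda,\dots,\lambda)$. Then $|\cK|$ is close to $|e^{2i\Theta}-1|$ times the modulus of the kick in Proposition \ref{pv}. On the shapes we set $\Phi=1$ and $\Lambda=0$. Property (P3) is clear. The gradients in (P2) are $O(\EE)$, by Cauchy's inequality on the discs of radius $c\lambda$.

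It remains to make $\cF$ small. The derivatives of $f,\tau,\Omega$ and of the external fields with respect to the shapes are $O(\EE)$. For the energy, this uses the fact that the stream function of $\Delta_k$ is constant on $Y_k$ up to $O(\EE^2)$. The same fact gives $\zeta_kU(Y_k)\times Y'_k=O(1)$. By \eqref{kell} and \eqref{Yexp}, the kernel $\zeta_kk_{Y_k}$ is $O(\EE)$ apart from a bounded term involving only the modes $\pm1$, which is removed by $\Pi$.

Hence $G=O(\EE)$, except for the block through which $\xi$ acts on the shapes, which is $O(1)$. Take this block as $G_0$. Then $G_0W=W^2=0$, and \eqref{red} gives $G=O(\EE J^C)$. Here $J$ and $1/\varrho$ are bounded by powers of $\log\lambda$. A bounded number of further reduction steps with $G_0=G$ therefore gives the accuracy $\delta_0$, with $P\le\lambda^2$.
\end{proof}

\section{Existence of distant satellites}\label{satel}

\subsection{Motion of the distant fluid}
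Along a letter, a distant particle moves with the velocity $\tau u-\Omega x^\perp$. Since $m_1=0$, the variable $X=1/x$ satisfies
\begin{equation}\label{X}
\partial_sX=i\Omega X-\frac{i\tau}{2\pi}X^2\Big(m_0\bar X+\sum_{l\geq2}\bar m_l\bar X^{l+1}\Big).
\end{equation}
Let $r_-=\max(P^{C_1},\delta^{-c_1})$. The absolute constant $C_1$ is taken large compared with the exponents $C$ below.

\begin{lemma}\label{far}
Consider a pair of accuracy $\delta$. In the region $|r|\geq r_-$, $|\im\phi|\le1$, there are coordinates $(r,\phi)$ which are holomorphic, real for real data and $O(P^Cr^{-3})$ close to the polar coordinates, and in which the letters act on the particles by
\begin{align*}
A&:(r,\phi)\mapsto\big(r,\phi+\varpi(r)\big)+O(\delta),\\
B&:(r,\phi)\mapsto\Big(r+\frac{\im(\cK e^{-2i\phi})}{2\pi r^3}+O(P^Cr^{-4}),\ \phi-\Theta_B+O(P^Cr^{-2})\Big).
\end{align*}
The function $\varpi$ is holomorphic, and $\varpi(r)=-\Theta_A+\frac{m_0}{2\pi r^2}\int_A\tau+O(P^Cr^{-4})$.
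\end{lemma}

\begin{proof}
By \eqref{X}, a letter $W$ acts by
$$
X\mapsto e^{i\Theta_W}X\Big(1-\frac{im_0}{2\pi}X\bar X\int_W\tau+O(P^C|X|^4)\Big).
$$
This map is holomorphic in $(X,\bar X)$ on a bidisc of radius $P^{-C}$. In polar coordinates, it changes the radius by $\im(Q_We^{-2i\phi})/(2\pi r^3)+O(P^Cr^{-4})$.

By (P4) and the choice of $c_2$, the numbers $e^{il\Theta_A}-1$ are bounded away from $0$ for $1\le|l|\le M$. We can thus remove from the map of $A$, degree by degree, the monomials $X\cdot X^p\bar X^q$ with $p\ne q$ and $p+q\le M$. We obtain
$$
X\mapsto X\Big(\mathsf h(X\bar X)+O\big((P^C|X|)^{M+1}\big)\Big).
$$
The constants depending on $M$ are absorbed in $P$, since $P\geq\lambda$. For real $\zeta$ the map comes from an area preserving homeomorphism of the plane, so each large Jordan curve around the origin meets its image. This forces $\mathsf h\bar{\mathsf h}=1$ up to the same order, and the identity extends to complex $\zeta$. We get the formula for $A$, with an error less than $|r|^{-M/3}\le\delta$.

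The first change of variables subtracts $\im\big(Q_Ae^{-2i\phi}/(z_A-1)\big)/(2\pi r^3)$ from the radius. Together with the definition of $\cK$, this gives the formula for $B$.
\end{proof}

We shall use the radial scale
$$
h(r)=\frac{|\cK|}{20\pi r^3},
$$
so that the letter $B$ displaces the radius with amplitude $10h$.

\subsection{Adding a massless satellite}
We introduce the standard map and the box
\begin{equation}\label{std}
y_+=y-10\sin2\varphi,\quad\varphi_+=\varphi-10y_+,\qquad\mathcal B=\{|\varphi|\le\pi/8,\ |y|\le1\}.
\end{equation}
The origin is a hyperbolic fixed point. We fix a positive integer $n_0$ whose distance to $\pi\ZZ$ is sufficiently small. The constant $c_2$ is chosen after $n_0$, so that $z_A^{n_0}$ is close to $1$ but bounded away from it.

\begin{proposition}\label{add}
Consider pairs with $N$ patches, accuracy $\delta$ and bound $P=\delta^{-o(1)}$, where $\delta\to0$. For small $\delta$, and after a substitution which keeps $P=\delta^{-o(1)}$, there are an integer $L$ and a radius $r_*=\delta^{-7c_1/6+o(1)}$ with the following properties.
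\begin{enumerate}
\item In the variables $\varphi=\phi-\frac12\arg\cK$ and $y=(r-r(\zeta))/h(r_*)$, where $r(\zeta)=r_*+O(P^C)$, the {\rm cycles}
$$
A_1=BA^L,\qquad B_1=A^{n_0}BA^{L-n_0}
$$
act by maps which are uniformly close to \eqref{std} on a fixed complex neighborhood of $\mathcal B$.
\item There is a pair of accuracy $\delta^{3/2}$ with one more satellite, which is massless and has $r_{N+1}=r_*$. Its matrix $\Phi$ is triangular. For the first $N$ patches, its data are within $\delta^{1/2}$ of words in $A_1,B_1$. At the beginning of each cycle, the new satellite is close to the center of $\mathcal B$.
\end{enumerate}
\end{proposition}

\begin{proof}
We add the parameter $\zeta_{N+1}$, centered at $\lambda$, and we drop the index $N+1$ from $x$, $\nu$ and $\cD$.

{\bf Step 1: the shape as a function of the position.} We seek a solution of \eqref{kida} along \eqref{X} in the form
$$
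\beta=\sum_{2\le p+q\le M}\beta_{pq}(s)X^p\bar X^q.
$$
Since $S=O(\bar X^2)$, the coefficients satisfy equations
$$
\partial_s\beta_{pq}+i\Big((p-q+2)\Omega-\frac{\tau\zeta_{N+1}}2\Big)\beta_{pq}=g_{pq},
$$
where $g_{pq}$ involves only coefficients of lower degree. These equations are admissible, because $\Omega$ and $\tau$ do not depend on $\zeta_{N+1}$. We solve them by applying Proposition \ref{subst} once for each degree. All the bounds remain $\delta^{-o(1)}$, and the residual of \eqref{kida} is less than $\delta^2$ for $|x|\geq\delta^{-c_1}$. We define $\nu$ by \eqref{kida}, so that
\begin{equation}\label{nu}
\nu+\Omega-\frac{\tau\zeta_{N+1}}2=O\big(\delta^{-o(1)}|X|^4\big).
\end{equation}

Let $\cR_3$ be the diagonal block of $\cR$ for the new shape. By \eqref{kell}, it is $O(|X|^4)$. Its terms of degree at most $7$ only couple $j$ to $-j$, for $|j|=2,3$. Let $\cD^0$ be the value of $\cD$ at $X=0$. In the same way as above, we solve $\partial_sK+[\cD^0,K]=-\cR_3$ along \eqref{X} up to degree $7$, with $K=O(|X|^4)$. With $\Phi=1+K$ and $\Lambda=0$, this block of $\cF$ is
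\begin{equation}\label{F3}
O\big(\delta^{-o(1)}|X|^8+\delta^2\big).
\end{equation}
From now on, $A$ and $B$ denote the letters obtained after these substitutions.

{\bf Step 2: the cycles.} Choose $L\in[\delta^{-7c_1},J^2\delta^{-7c_1}]$ with $L\Theta_A$ within $1/J$ of $2\pi\ZZ$ at the center. By Lemma \ref{far}, there is a radius $r_*$ of the announced size such that, at the center,
$$
L\varpi'(r_*)h(r_*)=-10+o(1),\qquad L\varpi(r_*)-\Theta_B\in2\pi\ZZ.
$$
Indeed, once the first condition holds, the second is reached by moving $r_*$ by at most $h$. On the polydisc of radius $r_*^{-3}$ we define $r(\zeta)$ by keeping $L\varpi(r(\zeta))-\Theta_B$ constant. Since $|\varpi'|\geq cr_*^{-3}$, we have $r(\zeta)=r_*+O(P^C)$.

The errors accumulated along $A^L$ are $O(L^2\delta)=o(h)$. Lemma \ref{far} then shows that $A_1$ acts by \eqref{std}, up to $o(1)$. The same holds for $B_1$, with $\sin2(\varphi-n_0\Theta_A)$ in place of $\sin2\varphi$. This proves (1).

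{\bf Step 3: the position.} By the persistence of hyperbolic orbits, the sequence $\cdots A_1A_1B_1A_1A_1\cdots$ has a unique trajectory which is near the origin of $\mathcal B$ at the beginning of every cycle. It is hyperbolic and holomorphic in $\zeta$, and it is homoclinic to the periodic trajectory of $A_1$. Within a cycle, the derivative of the flow and its inverse are $O(r_*^C)$, by Cauchy's inequality and the conservation of area.

We apply the window construction with $n\in[J,J^3]$, chosen so that $2n\Theta_{A_1}$ is within $1/J$ of $2\pi\ZZ$. The new letters lie above the words
$$
A_1^nB_1A_1^n\qquad\hbox{and}\qquad A_1^{n+1}B_1A_1^{n-1}.
$$
Their length is $T=r_*^{6+o(1)}$, and we restrict the polydisc to the radius $1/(TJ^2)$. Property (P4) holds by the choices of $L$ and $n$. For real $\zeta$ the new kick has modulus $|1-z_{A_1}|\,|1-z_A^{n_0}|\,|\cK|$, and it is comparable to $\cK$ on the whole polydisc.

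The two new exponents have size $r_*^{-6+o(1)}$, which is much smaller than the old ones. This gives (P3). They are holomorphic on the polydisc of radius $r_*^{-3}$, and so is the left side of \eqref{nu}. Their gradients are therefore at most $r_*^{-1+o(1)}$, which gives (P2). With the shape of Step 1, we have $\cE=O(\delta)$.

{\bf Step 4: reduction.} We start with the block diagonal matrix $\Phi$ given by the old pair and by Steps 3 and 1. The matrix $G$ is triangular. Its first two diagonal blocks are $O(r_*^C\delta)$. The third one is $r_*^{-8+o(1)}$ by \eqref{F3}, whereas $1/\varrho=r_*^{6+o(1)}$. By \eqref{red}, a bounded number of reduction steps on this block makes it less than $\delta$. They create entries of $\Lambda$ whose gradients are at most $r_*^{-2+o(1)}$.

The strictly lower blocks are $O(r_*^C)$. Take their sum as $G_0$. Then $W^3=0$, so no smallness is needed to invert $1+W$. After this step all the blocks are $O(r_*^C\delta)$, except the corner one, which a second step reduces to the same size. If $c_1$ is small compared with $c_0$, we have reached the accuracy $\delta^{3/4}$, with a bound $r_*^C\le\delta^{-c_0/2}$. Two applications of Proposition \ref{newton} conclude the proof.
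\end{proof}

\section{Existence of spreading solutions}\label{final}

\subsection{Exact solutions on a half-line}
A {\it tower} is a sequence of pairs of accuracies $\delta_n$, defined from some level on, each of which is a successor of the previous one. Its polydiscs shrink to a real parameter, at which all the data are now evaluated. Set
$$
\cT_n=\delta_n^{-1/100},\qquad R_n=\cT_n^{1/100}.
$$
With the letters of level $n$, whose length is $T$, we form the word
\begin{gather*}
W_n=A^{L_0}\big(BA^{L_1}\big)^{L_2}A^{L_3},\\
L_0=\lceil\cT_n^{4/5}/T\rceil,\quad L_1=\lceil R_{n+1}^7\rceil,\quad L_2=\lceil R_{n+1}^5\rceil,\quad L_3=\lceil\cT_n/T\rceil.
\end{gather*}
We place these words on consecutive intervals $[s_n,s_{n+1}]$, starting from $s_0=\lceil\cT_0^{2/3}\rceil$. A tower which begins at a later level inherits its first time from the tower it was derived from. Then
$$
\cT_n^{2/3}\le s\le3\cT_n\qquad\hbox{on }[s_n,s_{n+1}].
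$$
Since $c_0$ is small, every factor $P_n^C$ below is less than $\cT_n^{1/1000}$, and $r_-<R_n/4$.

At $s_{n+1}$ the data jump by at most $\delta_n^{1/2}$. We remove this jump by interpolating on the preceding unit interval and normalizing. The result is the {\it reference path} $(\UU^0,\nu,\Phi)$ of the tower. With $\Lambda=\lim\Lambda_n$, it satisfies
$$
\|\cE(s)\|_2+\|\cF(s)\|_2\le s^{-40}.
$$
In what follows, $\nu$ is always that of the reference path.

\begin{proposition}\label{shadow}
Let $w\le s^{-30}$ be a positive Lipschitz function on $[s_*,\infty)$ with $30\le-s\,\partial_sw/w\le40$. Let $\UU$ be a real normalized path such that, for some $\sigma\in(1,2]$,
$$
\|\UU-\UU^0\|_\sigma\le s^{-20},\qquad\|\cE(\UU)\|_\sigma\le w.
$$
Then \eqref{sys} has a real solution on $[s_*,\infty)$ within $s^3w$ of $\UU$, in the norm of index $\sigma-1/\log s_*$.

If the last satellite is massless and $\Phi$ is triangular, the same statement holds for the system of the other patches. It also holds for the equation of the last shape alone, the other unknowns being given.
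\end{proposition}

\begin{proof}
Consider $\partial_sy+\gamma y=g$, where $\re\gamma=\chi$ is constant. If $\chi\le0$, we integrate from $+\infty$. If $\chi>0$, we integrate from $\max(s_*,100/\chi)$. In both cases $|g|\le s^aw$, with $0\le a\le3$, implies $|y|\le Cs^{a+1}w$, uniformly in $\gamma$. This gives right inverses for $\partial_s+\cD+\Lambda$ and for $\partial_s+\nu_k\partial_\theta$, with the loss of one power of $s$.

Along any path within $2s^{-20}$ of the reference, we have $\|\Phi^{-1}\cF\|\le s^{-15}$, after lowering $\sigma$ by $1/(2\log s_*)$. By \eqref{conj} and a Neumann series, $\mathcal L$ has a right inverse with the loss $P^Cs$.

We now alternate normal and tangential corrections, as in Proposition \ref{newton}, with $\hat\nu=0$. At step $l$ we lower $\sigma$ by $d_l=2^{-l-2}/\log s_*$. If the residual is at most $\eta_lw$, the correction is at most $d_l^{-C}s^{5/2}\eta_lw$. By Lemma \ref{lin} we may take
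$$
\eta_{l+1}=d_l^{-C}s_*^{-20}\eta_l^2,\qquad\eta_0=1.
$$
Since $s_*$ is large, the iteration converges with the stated bound. In the triangular case, each diagonal block of $\Phi$ satisfies \eqref{conj} for the corresponding subsystem, and the same proof applies.
\end{proof}

We say that a solution on $[s_*,\infty)$ {\it follows} the tower if, for some $\sigma>1$,
$$
\sup_{s\geq s_*}s^{20}\|\UU-\UU^0\|_\sigma<1\qquad\hbox{and}\qquad\|\UU-\UU^0\|_\sigma=O(s^{-33}).
$$
From here on, the constants in estimates as $s\to\infty$ may depend on the solution. We shall lower $\sigma$ by $O(1/\log s_n)$ for a subsequence of the levels. These losses have a small sum, so $\sigma$ stays above $3/2$.

\begin{coro}\label{resolve}
Let a solution follow a tower on $[s_*,\infty)$. Modify the tower from the level $n$ on, possibly after giving a size at most $\delta_n$ to a massless satellite. For large $n$ there is a solution which follows the new tower on $[s_*,\infty)$, at a distance $O(s^{-37})$ from its reference path. As $n\to\infty$, its value at $s_*$ and the parameter $\zeta$ converge to the original ones.
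\end{coro}

\begin{proof}
Fix a large $\bar s$. Take the old solution on $[s_*,\bar s]$ and the new reference path after $\bar s+1$, and interpolate in between. As $n\to\infty$ the new parameter tends to the old one, because both belong to the polydisc of level $n-1$. So the new reference path tends to the old one on $[s_*,\bar s+1]$.

For large $n$, the residual is thus arbitrarily small before $\bar s$. It is $O(\bar s^{-32})$ on $[\bar s,\bar s+1]$, and at most $s^{-40}$ afterwards. Proposition \ref{shadow} applies with $w=\min(\bar s^{-1}s^{-30},\bar s^{\,9}s^{-40})$. Since $\bar s$ is arbitrarily large, the result follows.
\end{proof}

\subsection{Transport of a material curve}
Consider a solution following a tower, and a compact curve transported by its flow. We say that $(G_n)$ holds if, at the time $s_n$,
\begin{itemize}
\item the curve meets the interior of $D_1$, avoids $\overline{D_2}$ and meets $\{|x|>R_n\}$;
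\item the oscillation along the curve of a continuous determination of $\arg(x-x_2)$ is less than $\cT_n^{7/10}$.
\end{itemize}
These conditions are open. In the coordinates of Lemma \ref{far}, a {\it winding arc at $\bar r$} is a piece of the curve which lies in $|r-\bar r|\le h(\bar r)$ and along which $\phi$ varies by at least $4\pi$.

\begin{lemma}\label{trip}
If $s_n\geq s_*$, then $(G_n)$ implies $(G_{n+1})$. Moreover, at the time $s_{n+1}$ and in the coordinates of level $n$, there is a winding arc at every $\bar r\in[2r_-,R_n]$.
\end{lemma}

\begin{proof}
We write $\cT=\cT_n$. The solution is within $\cT^{-13}$ of the letters. Hence Lemma \ref{far} describes the true flow in the region $r_-\le r\le3R_{n+1}$, with an additional error $\cT^{-12}$ per letter. The errors accumulated along a power of $A$ are negligible compared with $h$.

Outside $D_2$, the angular velocity around $x_2$ is at most $C\lambda$. The oscillation of $\arg(x-x_2)$ therefore grows at most at the rate $C\lambda$. At the time $s_{n+1}$ it is less than $C\lambda\cT<\cT_{n+1}^{7/10}$.

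At the time $s_n$, the curve contains an arc crossing the annulus $|r-\bar r|\le h(\bar r)/2$ with $\bar r=R_n/2$. The word $A^{L_0}$ shifts its two endpoints relative to each other by an angle at least
$$
c\,\cT^{4/5}P^{-1}R_n^{-6}\gg\cT^{7/10}.
$$
So it becomes a winding arc.

Now take a winding arc at some $\bar r\le2R_{n+1}+1$. It contains a piece of angular length at most $\pi$ on which the displacement caused by $B$ takes values close to $-10h$ and to $10h$. Its image under $B$ crosses each annulus $|r-\bar r'|\le h/2$ with $|\bar r'-\bar r|\le h$, within an angle $2\pi$. The word $A^{L_1}$ then produces a winding arc at $\bar r'$, since the relative shift is at least $cR_{n+1}/P$.

Thus each block $BA^{L_1}$ allows us either to increase $\bar r$ by $h$ or to keep it. Fewer than $CPR_{n+1}^4\le L_2$ blocks are needed to reach $2R_{n+1}$. The word $A^{L_3}$ hardly changes the radii, so $(G_{n+1})$ holds.

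At the beginning of $A^{L_3}$, the curve crosses each annulus $|r-\bar r|\le h/2$ with $2r_-\le\bar r\le R_n$, and its oscillation is at most $C\lambda\cT^{4/5}$. The relative shift caused by $A^{L_3}$ exceeds $\cT^{9/10}$. This proves the last assertion.
\end{proof}

\subsection{Proof of the Main Theorem}
Propositions \ref{first} and \ref{newton} give a tower with four patches. By Proposition \ref{shadow}, a solution follows it on $[s_0,\infty)$. We let $s_0$ correspond to the physical time $t=0$. At that time, let $\mathcal S$ be the segment which starts at $x_1$, points away from $x_2$ and ends on the circle $|x|=2R_0$. It satisfies $(G_0)$.

For $k\geq5$, let $0\le\Xi_k\le1$ be a continuous function which vanishes for $|x|\le r_k/4$ and equals $1$ for $|x|\geq r_k/2$. We construct by induction on $N\geq4$ a solution $\omega^N$ of \eqref{euler}. After some time $s_*=s_{n_*}$, it comes through Lemma \ref{true} from a solution following a tower with $N$ patches of positive sizes. This tower is given by Proposition \ref{newton} at all large levels. We require the following properties.
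\begin{itemize}
\item[(a)] The support of $\omega^N(0)$ is contained in $\{|x|<3R_0\}$.
\item[(b)] The image of $\mathcal S$ satisfies $(G_{n_*})$.
\item[(c)] For $5\le k\le N$ there are times $t_k\geq k$, with $r_k\geq t_k^{50c_1}$, such that
$$
\inf_{t\geq t_k}\int\Xi_k\,\omega^N(t)\,dx>\lambda\EE_k^2.
$$
The numbers $t_k$, $r_k$ and $\EE_k$ do not depend on $N$.
\end{itemize}
We have just obtained $\omega^4$.

Whenever we apply Corollary \ref{resolve}, we keep the physical time and the angle of the frame attached to $s_*$, and we solve \eqref{euler} backward from there. For large $n$, this operation preserves (a)--(c) and changes the initial datum by an arbitrarily small amount in $L^1$. Before $s_*$, this follows from the stability property recalled in Section \ref{prelim}. After $s_*$, the satellite number $k$ stays near the circle of radius $r_k$, and its circulation exceeds $3\lambda\EE_k^2$.

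Assume now that $\omega^N$ has been constructed.

{\bf Step 1: a massless satellite.} By \eqref{subpoly}, we can apply Proposition \ref{add} at a large level $n$. We replace the pair of level $n$ by its substitution from that proposition, we take the new pair at the level $n+1$, and we continue with Proposition \ref{newton}. By triangularity, the data of the first $N$ patches give a modification of the old tower. Corollary \ref{resolve} provides a solution with $N$ patches which follows it, at a distance $O(s^{-37})$, and which satisfies (a)--(c). By Lemma \ref{trip}, $(G_l)$ holds for all $l\geq n_*$, and there is a winding arc at $r(\zeta)$ at the time $s_{n+1}$.

{\bf Step 2: capture of a particle.} After $s_{n+1}$, the solution is within $\cT_n^{-13}$ of an infinite word in the cycles $A_1,B_1$. As in Step 2 of the proof of Proposition \ref{add}, its flow acts during each cycle by a map which is close to \eqref{std} on a complex neighborhood of $\mathcal B$. These maps are therefore $C^1$ close to \eqref{std} on $\mathcal B$.

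The winding arc contains a piece joining the two sides $\varphi=\pm\pi/8$ inside $\mathcal B$. At the ends of such a piece, $\varphi_+$ has opposite signs and modulus greater than $50$. Moreover $|y_+|<1$ wherever $|\varphi_+|\le\pi/8$. So its image contains another such piece. By compactness, there is a particle $x(s)$, starting on $\mathcal S$, which lies in $\mathcal B$ at the beginning of every cycle.

On the convex set $\mathcal B$, the Jacobian matrix of \eqref{std} in the variables $(\varphi,y)$ is
$$
\begin{pmatrix}1+200\cos2\varphi&-10\\-20\cos2\varphi&1\end{pmatrix},\qquad\cos2\varphi>0.7.
$$
In the maximum norm, it expands by more than $120$ the vectors whose first component is the larger one, and its inverse does the same for the other vectors. The reference position $x^0$ of the new satellite is an orbit of the true cycle maps, up to errors $O(s^{-37})$. Hence the distances $\ell_j$ between $x$ and $x^0$ at the beginnings of the successive cycles satisfy
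$$
\ell_j\le\tfrac1{100}\max(\ell_{j-1},\ell_{j+1})+O(j^{-37}).
$$
They are bounded, so $x(s)-x^0(s)=O(s^{-37})$.

With these exact values of the other unknowns, the reference shape of the new satellite has a residual $O(s^{-37})$. Proposition \ref{shadow}, with $w=s^{-36}$, gives an exact shape for large $s$. We have thus obtained a solution with $N+1$ patches, the last one massless, which follows the new tower on $[s_*',\infty)$ for some large $s'_*=s_{n'_*}$.

Let $t_{N+1}$ be the physical time corresponding to $s_{n+1}$. From that time on, $|x(s)|>\frac34r_{N+1}$. For large $n$ we have $N+1\le t_{N+1}\le C\delta_n^{-1/100}$ and $r_{N+1}\geq\delta_n^{-c_1}\geq t_{N+1}^{50c_1}$.

{\bf Step 3: a positive size.} Take a much larger level $n'$. Choose $\EE_{N+1}>0$ so small that the finitely many pairs of levels $n+1,\dots,n'$ keep their accuracies, and rebuild the tower above $n'$ with Proposition \ref{newton}. Corollary \ref{resolve}, applied on $[s_*',\infty)$, defines $\omega^{N+1}$.

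As $n'\to\infty$, its vorticity at the time $s'_*$ converges in $L^1$ to that of Step 1, and its last patch shrinks to the point $x(s_*')$. The backward flows converge uniformly. This patch therefore stays arbitrarily close to the particle $x$ at all earlier times $t\geq0$. In particular it starts near $\mathcal S$, and it lies in $\{|x|>r_{N+1}/2\}$ for $t\geq t_{N+1}$. Hence (a)--(c) hold for $N+1$. We can also arrange that
$$
\|\omega^{N+1}(0)-\omega^N(0)\|_{L^1}\le2^{-N}.
$$

{\bf Step 4: conclusion.} The data $\omega^N(0)$ converge in $L^1$ to a function $\omega_0$ supported in $\{|x|\le3R_0\}$, with values in $\{0\}\cup[\lambda-1,\lambda+1]$. Let $\omega$ be the corresponding solution. By stability and (c),
$$
\int\Xi_k\,\omega(t)\,dx\geq\lambda\EE_k^2>0\qquad\hbox{for all }k\geq5\hbox{ and }t\geq t_k.
$$
On the other hand, $\int\omega$ and $\int|x|^2\omega$ are conserved, so the support of $\omega(t)$ always meets the ball $\{|x|\le3R_0\}$. Therefore
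$$
d(t)\geq\frac{r_k}4-3R_0\geq\frac14t_k^{50c_1}-3R_0\qquad\hbox{for }t\geq t_k.
$$
Both assertions follow, with $\kappa=25c_1$. It remains to divide the vorticity by $\lambda-1$, to rescale time accordingly and to dilate the plane. This gives a datum supported in the unit disc with $\chi_D\le\omega_0\le\frac{\lambda+1}{\lambda-1}\chi_D$. Since $\lambda$ is arbitrarily large, the Main Theorem is proved. \qed

\begin{thebibliography}{99}

\bibitem{Aref} H. Aref, {\it Motion of three vortices}, Phys. Fluids 22 (1979), 393--400.

\bibitem{AA} S. Aubry and G. Abramovici, {\it Chaotic trajectories in the standard map. The concept of anti-integrability}, Phys. D 43 (1990), 199--219.

\bibitem{BHM} M. Berti, Z. Hassainia and N. Masmoudi, {\it Time quasi-periodic vortex patches of Euler equation in the plane}, Invent. Math. 233 (2023), 1279--1391.

\bibitem{BM} P. E. Blanksby and H. L. Montgomery, {\it Algebraic integers near the unit circle}, Acta Arith. 18 (1971), 355--369.

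\bibitem{Bur} J. Burbea, {\it Motions of vortex patches}, Lett. Math. Phys. 6 (1982), 1--16.

\bibitem{CMNO} M. S. A. C. Castilla, V. Moauro, P. Negrini and W. M. Oliva, {\it The four positive vortices problem: regions of chaotic behavior and the non-integrability}, Ann. Inst. H. Poincar\'e Phys. Th\'eor. 59 (1993), 99--115.

\bibitem{Erd} P. Erd\H{o}s, {\it On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940), 180--186.

\bibitem{FGL} J. Fan, D. Guo and X. Luo, {\it Large diameter growth for vortex patches}, arXiv:2611.23059.

\bibitem{GH} C. Garc\'ia and S. V. Haziot, {\it Global bifurcation for corotating and counter-rotating vortex pairs}, Comm. Math. Phys. 402 (2023), 1167--1204.

\bibitem{GuH} J. Guckenheimer and P. Holmes, {\it Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields}, Springer, 1983.

\bibitem{HHM} Z. Hassainia, T. Hmidi and N. Masmoudi, {\it Rigorous derivation of the leapfrogging motion for planar Euler equations}, arXiv:2311.15765.

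\bibitem{HM} T. Hmidi and J. Mateu, {\it Existence of corotating and counter-rotating vortex pairs for active scalar equations}, Comm. Math. Phys. 350 (2017), 699--747.

\bibitem{ISG} D. Iftimie, T. C. Sideris and P. Gamblin, {\it On the evolution of compactly supported planar vorticity}, Comm. Partial Differential Equations 24 (1999), 1709--1730.

\bibitem{Kida} S. Kida, {\it Motion of an elliptic vortex in a uniform shear flow}, J. Phys. Soc. Japan 50 (1981), 3517--3520.

\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba and J. Villanueva, {\it KAM theory without action-angle variables}, Nonlinearity 18 (2005), 855--895.

\bibitem{Mar} C. Marchioro, {\it Bounds on the growth of the support of a vortex patch}, Comm. Math. Phys. 164 (1994), 507--524.

\bibitem{MP} C. Marchioro and M. Pulvirenti, {\it Mathematical Theory of Incompressible Nonviscous Fluids}, Springer, 1994.

\bibitem{Mey} D. Meyer, {\it Long time confinement of multiple concentrated vortices}, preprint, 2025.

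\bibitem{Mos} J. Moser, {\it Convergent series expansions for quasi-periodic motions}, Math. Ann. 169 (1967), 136--176.

\bibitem{Sal} R. Salem, {\it Algebraic Numbers and Fourier Analysis}, Heath, 1963.

\bibitem{Tang} Y. Tang, {\it Nonlinear stability of vortex patches}, Trans. Amer. Math. Soc. 304 (1987), 617--638.

\bibitem{Y} V. I. Yudovich, {\it Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

\bibitem{Zb} S. Zbarsky, {\it From point vortices to vortex patches in self-similar expanding configurations}, Comm. Math. Phys. 388 (2021), 707--733.

\bibitem{Zig} S. L. Ziglin, {\it Nonintegrability of a problem on the motion of four point vortices}, Soviet Math. Dokl. 21 (1980), 296--299.

\end{thebibliography}

\end{document}
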